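# Lieb's permanental dominance conjecture holds for all but finitely many immanants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every sufficiently large $n$, the permanent of an $n\times n$ positive semidefinite matrix dominates all of its normalized immanants. More generally, Lieb's 1966 conjecture holds for every irreducible character of every primitive permutation group of sufficiently large degree. For all $n$, we also prove it for partitions with at most four rows, and for partitions whose first row is at least eight times the number of rows.

## 1. Introduction

For $G\le S_n$, an irreducible character $\chi$ of $G$, and an $n\times n$ matrix $A$, put
$$a_\sigma=\prod_i a_{i\sigma(i)},\qquad \bar d_\chi(A)=\frac1{\chi(1)}\sum_{\sigma\in G}\chi(\sigma)a_\sigma .$$
Lieb [Lie] conjectured that
$$\bar d_\chi(A)\le \operatorname{per}A \tag{1}$$
for every complex positive semidefinite (PSD) matrix $A$. The most studied case is that of immanants, where $G=S_n$ and $\chi=\chi^\lambda$ for a partition $\lambda\vdash n$. We then write $\bar d_\lambda$. This case is equivalent to the weak generalized bunching conjecture for bosons [GK].

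**Previous results.** Building on work of James–Liebeck [JL] and others, Pate [P1, P2] proved (1) for the shapes $(p,q^u,r^v,2^s,1^t)$ with $u\le2$, $v\le1$, for certain shapes with a rectangular tail, and for all immanants with $n\le13$. See [W] for a survey.

Li [Li] reached $n\le15$. He also obtained some four-row families and a criterion for shapes with a long first row. He showed that these families and Pate's class cover a proportion of the partitions of $n$ that tends to zero, even after adding all rectangular tails and closing under Pate's node-moving inequality.

For general subgroups, order four is treated in [Ze]. The stronger permanent-on-top conjecture is false [S].

**New results.**

**Theorem 1.** *There is an effectively computable $n_0$ such that, for all $n\ge n_0$,*
$$\bar d_\lambda(A)\le\operatorname{per}A\qquad\text{for every }\lambda\vdash n\text{ and every PSD }A .$$
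*More generally, for $n\ge n_0$, inequality (1) holds for every irreducible character of every primitive group $G\le S_n$.*

The statement about immanants follows from two complementary theorems. A *correlation matrix* is a PSD matrix with unit diagonal. Put
$$P_t(A)=\operatorname{per}\big((1-t)I+tA\big).$$
For correlation matrices, $P_t(A)$ is nondecreasing from $1$ to $\operatorname{per}A$ as $t$ goes from $0$ to $1$ (Lemma 9).

**Theorem 2 (wide shapes).** *Let $\lambda$ be a partition of any $n$, with $\ell$ rows. Then (1) holds for $\lambda$ if $\ell\le4$, or if $\lambda_1\ge8(\ell-2)$, or if $\lambda_1-\lambda_2\ge\ell-2$.*

**Theorem 3 (tall shapes).** *For every $p\in(0,1)$ there are $t<1$, $m_0$ and $n_1$ with the following property. Suppose $n\ge n_1$ and at most $pn$ boxes of $\lambda\vdash n$ lie in columns of height at most $m_0$. Then $\bar d_\lambda(A)\le P_t(A)$ for every correlation matrix $A$.*

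These results do not settle the whole conjecture. The constant $n_0$ is very large, and we do not compute it. Finitely many immanants remain open, as does (1) for general imprimitive and intransitive groups. No computer calculation is used.

**Sources of the methods.** Theorem 2 refines the two-block positivity of Lieb and Pate, which is also the basis of [Li]. The extra input is that $r$ vectors span at most $r$ dimensions, which we exploit through the oscillator algebra of [H]. Lemma 10 adapts the semidefinite relaxation and Gaussian rounding of [AGOS]. Replacing Gaussian factors one at a time and changing the covariance also appear in Zhang's proof of Chollet's conjecture [Zh].

## 2. Preliminaries

By diagonal scaling and continuity, it suffices to prove (1) for correlation matrices. We write $A[S]$ for a principal submatrix and $(x)_k=x(x-1)\cdots(x-k+1)$. We use three standard facts.

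**(F1)** For PSD $A$ and disjoint $S,J$, we have $\operatorname{per}A[S\cup J]\ge\operatorname{per}A[S]\operatorname{per}A[J]$ [Lie]. In particular, $\operatorname{per}A[S]$ increases with $S$ if all $a_{ii}\ge1$.

**(F2)** There is a tensor $u$, independent of $A$, with $\bar d_\chi(A)=\langle u,A^{\otimes n}u\rangle$. Hence for PSD $A,B$ the polynomial $s\mapsto\bar d_\chi(A+sB)$ has nonnegative coefficients.

**(F3)** Let $A$ be a correlation matrix with $\delta=\|A-I\|_F^2\le1/4$. The sum of $a_\sigma$ over transpositions is $\delta/2$. The sum of $|a_\sigma|$ over all other $\sigma\ne1$ is $O(\delta^{3/2})$. Indeed, cycle decomposition gives $\sum_\sigma|a_\sigma|\le\exp\sum_{k\ge2}\delta^{k/2}/k$.

Write $a_{ij}=x_i^*x_j$ with $x_i\in\mathbb C^n$. Let $z$ be a standard complex Gaussian vector and put $L_i=x_i^*z$. Wick's formula gives $\operatorname{per}A=\mathbb E\prod_i|L_i|^2$. Give holomorphic polynomials the norm $\|F\|^2=\mathbb E|F|^2$. The adjoint of multiplication by $x^*z$ is the directional derivative $\partial_x$. For a unit vector $x$ and $\xi\in\mathbb C$, it follows that
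$$\|(x^*z+\xi)F\|^2=\|F\|^2+\|(\partial_x+\bar\xi)F\|^2. \tag{2}$$

Let $z_1,z_2,\dots$ be independent copies of $z$. We call the index a *colour*. For a set $C$ of $m$ indices and a bijective filling $T$ of $\lambda$ by $[n]$, define, up to sign,
$$\Delta_C=\frac{\det(x_i^*z_a)_{i\in C,\ a\le m}}{\sqrt{m!}},\qquad U_T=\prod_{C\text{ a column of }T}\Delta_C .$$
For uniformly random $T$ and every PSD $A$,
$$\bar d_\lambda(A)=\mathbb E_T\|U_T\|^2. \tag{3}$$
To see this, write $U_T=\sum v(a_1,\dots,a_n)\prod_i x_i^*z_{a_i}$. The tensor $v$ is a unit highest weight vector of weight $\lambda$. By Schur–Weyl duality it has $S_n$-type $\lambda$. Wick's formula gives $\|U_T\|^2=\sum_\sigma\langle v,\sigma v\rangle a_\sigma$, and averaging over conjugates turns $\langle v,\sigma v\rangle$ into $\chi^\lambda(\sigma)/\chi^\lambda(1)$.

## 3. Wide shapes

Let $\ell\ge2$ and write $\lambda=(r,\beta)$. Here $\beta$ has $q=n-r$ boxes, $m=\ell-1$ rows, and first row $b\le r$. We compare $\lambda$ with
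$$\lambda^+=(r+b,\beta_2,\beta_3,\dots),$$
the shape obtained by merging the first two rows.

**Lemma 4.** *Let $v\in(\mathbb C^m)^{\otimes q}$ be a highest weight vector of weight $\beta$ that is symmetric in its last $k$ positions. Let $\Pi$ project each of these positions onto the first basis vector. Then*
$$k!\,\|v\|^2\le(b+m-1)_k\,\|\Pi v\|^2 .$$

*Proof.* Let $e^{(p)}_{ac}$ be the matrix units in position $p$. Put $\pi_p=e_{11}^{(p)}$, $\Pi_p=\pi_p\cdots\pi_q$, and $J_p=\sum_{l<p}(l\ p)$. We have $\sum_le^{(l)}_{1a}v=\delta_{1a}bv$. Applying $e^{(p)}_{a1}$ and summing over $a$ gives
$$b\,\pi_pv=v+\sum_{l\ne p}(l\ p)\pi_pv .$$
If $l>p>q-k$, symmetry gives $(l\ p)\pi_pv=\pi_lv$. Applying $\Pi_{p+1}$ therefore yields $(b-J_p)\Pi_pv=(q-p+1)\Pi_{p+1}v$. Hence
$$\prod_{p>q-k}(b-J_p)\,\Pi v=k!\,v. \tag{4}$$

Since $\Pi$ commutes with $S_{q-k}$, we may assume that $v$ has a single $S_{q-k}$-type $\gamma$. By Pieri's rule, $\beta/\gamma$ is a horizontal strip. Its contents $c$ are therefore distinct integers in $[1-m,b-1]$. The product of Jucys–Murphy factors in (4) is self-adjoint and acts on $v$ by $\prod_c(b-c)\le(b+m-1)_k$. Now pair (4) with $v$. ∎

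Choose a uniformly random $r$-set $S\subset[n]$ and a uniformly random filling $T$ of $\beta$ by its complement. Put $U=U_T$ and $F=\prod_{i\in S}L_i$. Let $F^\sharp$ be $F$ with conjugated coefficients. In new variables $w$, put $\psi=U\cdot F^\sharp(w)$. Define
$$C_a=\sum_j\frac{\partial^2}{\partial z_{aj}\,\partial w_j}\quad(a\le m),\qquad X_k=\sum_{a_1,\dots,a_k}C_{a_1}^*\cdots C_{a_k}^*C_{a_1}\cdots C_{a_k}.$$
On polynomials homogeneous of degree $d$ in $w$, put
$$Q=\sum_{k=0}^d\frac{(-1)^kX_k}{k!\,(d)_k},\qquad Q^+=\sum_{k=0}^d\frac{C_1^{*k}C_1^k}{k!^2}.$$

**Lemma 5.** *We have $\bar d_\lambda(A)=\mathbb E\langle\psi,Q\psi\rangle$ and $\bar d_{\lambda^+}(A)=\mathbb E\langle\psi,Q^+\psi\rangle$.*

*Proof.* The columns of $\lambda^+$ are those of $\beta$ together with $r$ singletons. So (3) gives $\bar d_{\lambda^+}(A)=\mathbb E\|F(z_1)U\|^2$. Leibniz's rule gives the Newman–Shapiro identity [NS]:
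$$\|F(z_1)U\|^2=\sum_\alpha\frac{\|(\partial^\alpha F^\sharp)(\partial_{z_1})U\|^2}{\alpha!}=\|e^{C_1}\psi\|^2=\langle\psi,Q^+\psi\rangle .$$

For the other formula, let $V$ be the space of linear forms in $z$. View $F$ as a symmetric tensor in $V^{\otimes r}$. View $U$ as an $S_q$-invariant tensor in $(\mathbb C^m)^{\otimes q}\otimes V^{\otimes q}$; it has type $\beta$ in each factor. Let $e_\lambda$ be the isotypic projector on $V^{\otimes n}$. We claim that for every homogeneous $F$ of degree $r$,
$$\|e_\lambda(U\otimes F)\|^2=c_\lambda\langle\psi,Q\psi\rangle, \tag{5}$$
where $c_\lambda>0$ depends only on $\lambda$.

Both sides are Hermitian forms in $F$, so it suffices to check powers of linear forms. By unitary invariance, take $F$ to be the $r$th power of the first coordinate. Write $U=\sum_{j\le b}U_j$ according to the total degree in that coordinate, over all colours. Then
$$\langle\psi,Q\psi\rangle=\|F\|^2\sum_{j,k}(-1)^k\binom jk\|U_j\|^2=\|F\|^2\|U_0\|^2 .$$
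For $j>0$, the projector $e_\lambda$ kills $U_j\otimes F$, because the first coordinate occurs $r+j>\lambda_1$ times. For $j=0$, only permutations in $S_q\times S_r$ contribute to $\langle U_0\otimes F,e_\lambda(U_0\otimes F)\rangle$. The restriction of $\chi^\lambda$ to this subgroup contains $\chi^\beta\otimes1$ once. This proves (5).

The left side of (5) has the form $\langle L,e_\lambda YL\rangle$, with $L=L_1\otimes\cdots\otimes L_n$ and $Y\in\mathbb C[S_n]$. Averaging over relabellings makes $Y$ central. Thus $\mathbb E\langle\psi,Q\psi\rangle$ is a constant multiple of $\bar d_\lambda(A)$. Both equal $1$ at $A=I$. ∎

The map $\varphi\mapsto\sum C_{a_1}\cdots C_{a_k}\varphi\otimes e_{a_1}\otimes\cdots\otimes e_{a_k}$ is equivariant for the action of $GL_m$ on colours. So Lemma 4 gives, for every colour highest weight vector $\varphi$ of weight $\beta$,
$$k!\,\langle\varphi,X_k\varphi\rangle\le(b+\ell-2)_k\,\|C_1^k\varphi\|^2. \tag{6}$$
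If $r\ge b+\ell-2$, termwise comparison in Lemma 5 now gives $\bar d_\lambda\le\bar d_{\lambda^+}$. The next lemma allows the first two rows to be equal.

**Lemma 6.** *We have $\bar d_\lambda(A)\le\bar d_{\lambda^+}(A)$ for all PSD $A$, provided that*
$$(3r-1)_N\,(r)_N\ \ge\ (2r-2)_N\,(r+\ell-2)_N\qquad(0\le N\le r). \tag{7}$$

*Proof.* Fix $S$ and $T$. Choose orthonormal coordinates so that $F$ involves only the first $r$ of them. Discard the variables $w_j$ with $j>r$, and restrict the sum defining $C_a$ to $j\le r$. This changes neither quadratic form at $\psi$.

*Commutation relations.* Put $E_{ca}=\sum_{j\le r}z_{cj}\,\partial/\partial z_{aj}$. Then
$$\Omega_{ac}:=[C_a,C_c^*]=\delta_{ac}(r+\deg_w)+E_{ca},$$
$$[\Omega_{ac},C_e^*]=\delta_{ac}C_e^*+\delta_{ae}C_c^*,\qquad [C_e,\Omega_{ac}]=\delta_{ac}C_e+\delta_{ec}C_a .$$
Commuting $C_c^*$ to the left gives
$$X_kC_c^*=C_c^*X_k+k\sum_aC_a^*\big(\Omega_{ac}-(k-1)\delta_{ac}\big)X_{k-1}. \tag{8}$$
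Summing over $k$, we obtain, on polynomials of degree $d-1$ in $w$,
$$QC_c^*=\frac1d\sum_aC_a^*(d\,\delta_{ac}-\Omega_{ac})\,Q. \tag{9}$$

*Levels.* Let $\mathcal H_0=\bigcap_a\ker C_a$ and $\mathcal H_N=\sum_aC_a^*\mathcal H_{N-1}$. By induction on degree, these spaces span all polynomials. By (8), $X_k$ vanishes on $\mathcal H_N$ for $k>N$, so the $\mathcal H_N$ are mutually orthogonal. Consequently $C_a$ lowers $N$ by one, and both $Q$ and $Q^+$ preserve $N$. The colour action also preserves $N$. It therefore suffices to prove
$$\langle\varphi,Q\varphi\rangle\le\langle\varphi,Q^+\varphi\rangle$$
when $\varphi\in\mathcal H_N$ has degree $r$ in $w$ and is a colour highest weight vector of weight $\beta$. Necessarily $N\le r$.

*Upper bound for $Q$.* The operators $E_{ca}$ define a second action of $\mathfrak{gl}_m$, which also preserves levels. Call its isotypic types *partial types*. By the Littlewood–Richardson and Cauchy rules, every partial type $\kappa$ occurring in $\varphi$ is contained in $\beta$ and has at most $r$ rows. Its contents lie in $[1-r,r-1]$.

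The map $\sum_c e_c\otimes\varphi_c\mapsto\sum_c C_c^*\varphi_c$ is equivariant for this action. On the tensor product of $\mathbb C^m$ with an irreducible module, $\sum e_{ac}\otimes E_{ca}$ acts on each summand by the content of the added box.

Start from a partial type $\gamma$ in $\mathcal H_0$, of degree $r-N$ in $w$. Apply this map $N$ times, adding boxes of contents $c_1,\dots,c_N$ to reach $\kappa$. At step $j$, the matrix $(\Omega_{ac})$ acts by $2r-N+j-1+c_j$. By (8) and (9), the operators $Q$ and $X_N$ act on the resulting space by the scalars
$$Q=\frac{(-1)^N}{(r)_N}\prod_j(r-1+c_j),\qquad X_N=N!\prod_j(2r-N+c_j).$$
These spaces span the part of $\mathcal H_N$ of partial type $\kappa$ and degree $r$ in $w$.

Since the $C_a^*$ commute, Pieri's rule shows that a nonzero space arises only if $\kappa/\gamma$ is a horizontal strip. So the $c_j$ are distinct. The ratio $(r-1+c)/(2r-N+c)$ is nonnegative and increasing on $[1-r,r-1]$. Therefore
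$$\langle\varphi,Q\varphi\rangle\le\frac{(2r-2)_N}{(3r-1-N)_N}\cdot\frac{\langle\varphi,X_N\varphi\rangle}{N!\,(r)_N}. \tag{10}$$

*Lower bound for $Q^+$.* The operators $C_1,C_1^*,\Omega_{11}$ span a copy of $\mathfrak{sl}_2$. Decompose $\varphi$ orthogonally into $\Omega_{11}$-eigenvectors of the form $C_1^{*j}\eta$ with $C_1\eta=0$. Write the eigenvalue as $g+1$, so that $r+2j\le g+1\le2r+b\le3r$. On such a vector,
$$C_1^{*k}C_1^k=(j)_k(g-j)_k,\qquad Q^+=\sum_k\binom jk\binom{g-j}k=\binom gj .$$
Only $j\le N$ occur, because $C_1^{N+1}\varphi=0$. Keep the terms with $j=N$, and use that $(g)_N/(g-N)_N$ is nonincreasing in $g$. Together with (6), this gives
$$\langle\varphi,Q^+\varphi\rangle\ge\frac{(3r-1)_N}{(3r-1-N)_N}\cdot\frac{\|C_1^N\varphi\|^2}{N!^2}\ge\frac{(3r-1)_N}{(3r-1-N)_N}\cdot\frac{\langle\varphi,X_N\varphi\rangle}{N!\,(r+\ell-2)_N}.$$
By (7), this is at least the bound in (10). ∎

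*Proof of Theorem 2.* Each hypothesis passes from $\lambda$ to $\lambda^+$, so by induction on $\ell$ it suffices to prove $\bar d_\lambda\le\bar d_{\lambda^+}$. The third hypothesis was handled after (6). If $r=1$, the theorem is the classical inequality $\det A\le\operatorname{per}A$. So let $r\ge2$ and put $e=\ell-2$.

The ratio of the two sides of (7) is the product, over $x=r,r-1,\dots,r-N+1$, of
$$\frac{(2r-1+x)\,x}{(r-2+x)(x+e)}.$$
The numerator minus the denominator is linear in $x$ and nonpositive at $x=0$. So any factors exceeding $1$ come first, and it suffices to check $N=r$. That is, we need
$$R_r:=\frac{(3r-1)_r}{(2r-2)_r}\ge\binom{r+e}{e}.$$

If $e\le r/8$, then $\binom{r+e}e\le9^e(9/8)^r\le(3/2)^r\le R_r$.

If $e\le2$, note that $R_2=10\ge\binom42$ and $R_3=14\ge\binom52$. For $r\ge3$,
$$\frac{R_{r+1}}{R_r}=\frac{3(3r+2)(3r+1)(r-1)}{4r(4r^2-1)}\ge\frac32\ge\frac{r+3}{r+1},$$
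so $R_r\ge\binom{r+2}2$ for all $r\ge2$. ∎

## 4. Four analytic lemmas

Write $\mathbb E_M$ for expectation when the colours are independent and each has covariance $M$. The first lemma removes a tall column at the cost of a small increase in covariance.

**Lemma 7.** *Let $|C|=m$, $s_i>0$, and $y\ge\frac1m\sum_{j\le m}\frac1j$. Suppose that $M$ and $M'=(M^{-1}-y\sum_{i\in C}s_ix_ix_i^*)^{-1}$ are positive definite. Then every holomorphic polynomial $F$ satisfies*
$$\mathbb E_M|\Delta_CF|^2\le\Big(\prod_{i\in C}\frac{\exp(s_ix_i^*Mx_i-1)}{s_i}\Big)\,\mathbb E_{M'}|F|^2 .$$

*Proof.* A linear change of variables reduces to $M=I$. We may assume that the $x_i$, $i\in C$, are linearly independent. Write $\sum_{i\in C}s_ix_ix_i^*=\sum_{k\le m}\tau_ku_ku_k^*$ with $u_k$ orthonormal. Then
$$|\Delta_C|^2=\frac{\prod_k\tau_k}{\prod_is_i}\,|\Delta|^2,\qquad\text{where }\Delta=\frac{\det(u_k^*z_a)}{\sqrt{m!}} .$$
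By orthogonality, we may assume that for each $k$ the polynomial $F$ is homogeneous of some degree $N_k$ in the variables $(u_k^*z_a)_a$.

On polynomials with values in the exterior algebra of $\mathbb C^m$, let $D_k$ be exterior multiplication by $\sum_{a\le m}(u_k^*z_a)e_a$. On $j$-forms, $D_k^*D_k+D_kD_k^*$ equals $m-j$ plus the degree in $(u_k^*z_a)_{a\le m}$. Applying $D_1,\dots,D_m$ to $F$ in turn gives
$$\|\Delta F\|^2\le\prod_k\Big(1+\frac{N_k}{m-k+1}\Big)\|F\|^2 .$$
Take the geometric mean of this bound over all orderings of the $u_k$. The AM–GM inequality gives $\|\Delta F\|^2\le\prod_k(1+yN_k)\|F\|^2$. Finally,
$$\tau(1+yN)\le e^{\tau(1+yN)-1}\le e^{\tau-1}(1-y\tau)^{-N}.$$
The lemma follows because $\sum\tau_k=\sum s_i|x_i|^2$ and $\prod_k(1-y\tau_k)^{-N_k}\|F\|^2=\mathbb E_{M'}|F|^2$. ∎

From now on $A$ is a correlation matrix, so the $x_i$ are unit vectors. For any matrix $A'$, the number $P_u(A')$ is the expectation of $\operatorname{per}A'[S]$ when each index enters $S$ independently with probability $u$.

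**Lemma 8.** *Let $0<u<t\le1$ and $\alpha=ut/(t-u)$. If $B$ is PSD and $\alpha\|B\|\le1/2$, then*
$$P_u(A+B)\le e^{2\alpha\operatorname{tr}B}P_t(A).$$

*Proof.* For $\xi\in\mathbb C$, identity (2) and Cauchy–Schwarz give
$$\begin{aligned}\mathbb E\big[(1-u+u|L_i+\xi|^2)|F|^2\big]&\le(1+\alpha|\xi|^2)\|F\|^2+t\|\partial_{x_i}F\|^2\\&\le e^{\alpha|\xi|^2}\,\mathbb E\big[(1-t+t|L_i|^2)|F|^2\big].\end{aligned}$$
This remains true with $|F|^2$ replaced by a sum of such squares. Now
$$P_u(A+B)=\mathbb E\prod_i(1-u+u|L_i+\xi_i|^2),$$
where $(\xi_i)$ is an independent Gaussian vector of covariance $B$. Condition on this vector and replace the factors one at a time. The total cost is $\mathbb Ee^{\alpha\sum|\xi_i|^2}=\det(I-\alpha B)^{-1}\le e^{2\alpha\operatorname{tr}B}$. ∎

The next lemma supplies the gain that will pay for all error terms.

**Lemma 9.** *The function $P_u(A)$ is nondecreasing on $[0,1]$. For $0<t_0<t<1$ there is $c=c(t_0,t)\in(0,1]$ such that every correlation matrix admits a partition $[n]=H\sqcup\Lambda$ with*
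$$\|A[\Lambda]\|\le1/c,\qquad P_t(A)\ge e^{cK}P_{t_0}(A),\qquad\text{where }K=|H|+\|A[\Lambda]-I\|_F^2 .$$

*Proof.* For $0<u<1$ put $f_i=1-u+u|L_i|^2$, $W=\prod_jf_j$ and $W_i=W/f_i$. Let $\mu$ and $\mu_i$ be the probability measures with densities proportional to $W$ and $W_i$ with respect to Gaussian measure.

The function $W_i$ is a sum of squared moduli of holomorphic polynomials. Expanding these in powers of $L_i$ shows that, under $\mu_i$, the variable $|L_i|^2$ has density $e^{-x}\sum_k\pi_kx^k/k!$ for some probability vector $(\pi_k)$. Put
$$\nu_i=\sum_kk\pi_k=\mathbb E_{\mu_i}|L_i|^2-1\ge0 .$$
Then $\mathbb EW=(1+u\nu_i)\mathbb EW_i$, and
$$\frac d{du}\log P_u(A)=\sum_i\frac{\nu_i}{1+u\nu_i}\ge0 .$$
Choose $u\in[t_0,t]$ by the mean value theorem, and let $H=\{i:\nu_i>1/10\}$. Then
$$\frac{\log(P_t/P_{t_0})}{t-t_0}\ge\frac{|H|}{11}+\frac{10}{11}\sum_{i\in\Lambda}\nu_i. \tag{11}$$

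For $i\in\Lambda$ we have $\pi_0\ge9/10$. So under $\mu$, the density of $|L_i|^2$ is at least $\frac9{11}(1-u+ux)e^{-x}$. This gives
$$\mu(f_i\le5)\ge\tfrac9{11}(1-6e^{-5})>\tfrac34\qquad(i\in\Lambda). \tag{12}$$

For a unit vector $v$, we have $\partial_v\bar\partial_v\log f_j=u(1-u)|x_j^*v|^2f_j^{-2}$. Also $\partial_v\bar\partial_v\Phi\ge\Phi\,\partial_v\bar\partial_v\log\Phi$ for every smooth $\Phi>0$. Integrate this inequality against Lebesgue measure, with $\Phi=We^{-|z|^2}$. The left side integrates to zero, so
$$1\ge u(1-u)\sum_j|x_j^*v|^2\,\mathbb E_\mu f_j^{-2}\ge\frac{3u(1-u)}{100}\sum_{j\in\Lambda}|x_j^*v|^2 .$$
This bounds $\|A[\Lambda]\|=\|\sum_{j\in\Lambda}x_jx_j^*\|$.

Gaussian integration by parts similarly gives
$$\nu_i=\frac{\mathbb E\,\partial_{x_i}\bar\partial_{x_i}W_i}{\mathbb EW_i}\ge u(1-u)\sum_{j\ne i}|a_{ij}|^2\,\mathbb E_{\mu_i}f_j^{-2}.$$
For $i,j\in\Lambda$, (12) shows that both $f_i$ and $f_j$ are at most $5$ with $\mu$-probability at least $1/2$. Hence $\mathbb E_{\mu_i}f_j^{-2}\ge\mathbb E_\mu[f_i^{-1}f_j^{-2}]\ge1/250$. Therefore
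$$\sum_{i\in\Lambda}\nu_i\ge\frac{u(1-u)}{250}\|A[\Lambda]-I\|_F^2 ,$$
and (11) completes the proof. ∎

**Lemma 10.** *For $H\subset[n]$ and $\varepsilon>0$ there are weights $s_i\in(0,1]$, $i\in H$, such that $\sum_{i\in H}s_ix_ix_i^*\le2\varepsilon^{-2}I$ and*
$$\prod_{i\in J}s_i^{-1}\le e^{\varepsilon|H|}\,\varepsilon^{|J|}\operatorname{per}A[J]\qquad\text{for all }J\subset H':=\{i\in H:s_i<1\}.$$

*Proof.* Maximize $\sum\log s_i$ subject to $s_i\le1$ and the stated matrix inequality. The constraints are strictly feasible. So there is a PSD Lagrange multiplier $Y$ satisfying $x_i^*Yx_i\le1/s_i$, with equality on $H'$, and
$$2\varepsilon^{-2}\operatorname{tr}Y=\sum_{i\in H}s_i\,x_i^*Yx_i\le|H| .$$
Apply the pointwise bound $|F(\xi)|^2\le e^{|\xi|^2}\|F\|^2$ to $F=\prod_{i\in J}L_i$. Take logarithms and average over a Gaussian $\xi$ of covariance $2Y/\varepsilon$. A standard complex Gaussian scalar $g$ has $\mathbb E\log|g|^2=-0.577\ldots>-\log2$. Hence
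$$\log\operatorname{per}A[J]\ge\sum_{i\in J}\log\frac1{\varepsilon s_i}-\varepsilon|H| .\qquad∎$$

## 5. Tall shapes, and all large immanants

*Proof of Theorem 3.* Fix $p<p_1<p_2<t_0<t<1$ with $t^2>p_1$, and require $m_0\ge1/(p_1-p)$. Take $c,H,\Lambda,K$ from Lemma 9.

**Step 0: small $K$.** Counting columns gives $\lambda_1\le pn+n/m_0\le p_1n$. The normalized character of a transposition is the sum of the contents divided by $\binom n2$, which is at most $\lambda_1/n$. If $K\le1/4$, then $H=\varnothing$, and (F3) gives
$$P_t(A)-\bar d_\lambda(A)\ge(t^2-p_1)K/2-O(K^{3/2}).$$
So we may assume $K\ge K_0$, where $K_0>0$ depends only on $p$.

Fix $\varepsilon=\min(c/4,\,p_2-p_1)$. Take the weights from Lemma 10, and set $s_i=1$ on $\Lambda$. For $D\subset[n]$ put $R_D=\sum_{i\in D}s_ix_ix_i^*$. Then
$$R_D\le\rho I,\qquad\rho=c^{-1}+2\varepsilon^{-2}.$$
Let $y=\frac1{m_0}\sum_{j\le m_0}\frac1j$, which tends to $0$ as $m_0\to\infty$. Assume $\theta:=8y\rho\le1/2$. Constants in $O(\cdot)$ below depend only on $p$, unless a subscript says otherwise.

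**Step 1: remove the tall columns.** In (3), let $D$ be the set of entries in columns of height greater than $m_0$. Let $S=[n]\setminus D$, and let $\mu$ be the partition formed by the remaining columns. Apply Lemma 7 to the tall columns one at a time.

After removing a set $D'$, the covariance is $(I-yR_{D'})^{-1}\le I+2yR_{D'}$. Since $s_i\le1$, the exponents in Lemma 7 sum to at most
$$y\sum_{i\ne j}s_is_j|a_{ij}|^2\le y\big(\|A[\Lambda]-I\|_F^2+2\rho|H|\big)=O(y)K .$$
The final covariance $M=(I-yR_D)^{-1}$ depends only on $S$. Put $A_M=(x_i^*Mx_j)$. Averaging over the fillings of $\mu$ by $S$ and using (3) again, we get
$$\bar d_\lambda(A)\le e^{O(y)K}\,\mathbb E_S\Big[\bar d_\mu(A_M[S])\prod_{i\in H'\setminus S}s_i^{-1}\Big], \tag{13}$$
where $S$ is a uniformly random set of size $|\mu|\le pn$.

**Step 2: bound $A_M$ by a matrix independent of $S$.** Let $\Pi$ be the projection onto the span of $\{x_i:i\in H\}$. Let $X$ have columns $x_i$, $i\in\Lambda$, and put $E=A[\Lambda]-I$.

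For a coefficient vector $\alpha$ supported on $S$, put $v=\sum_{i\in H}\alpha_ix_i$ and $u=X\alpha_\Lambda$. With $|x|_M^2=x^*Mx$,
$$\begin{aligned}|(1-\theta)v+u|_M^2&\le|(1-\theta)v+u|^2+\tfrac\theta2|v|^2+4y\,u^*R_Du\\&\le|v+u|^2+\theta|\Pi u|^2+4y\,u^*R_Du .\end{aligned}$$
The second line uses $2|v^*u|\le|v|^2+|\Pi u|^2$ and $\theta\le1/2$. Since $\alpha$ vanishes on $D$,
$$u^*R_Du\le|E\alpha_\Lambda|^2+\rho|\Pi u|^2 .$$

Define $B=(\theta+4y\rho)X^*\Pi X+4yE^2$, extended by zero outside $\Lambda$, and put $A'=A+B$. The matrix $B$ is PSD and independent of $S$, and it satisfies
$$\|B\|=O(y),\qquad\operatorname{tr}B=O(y)K .$$
We have shown that $A_M[S]$, with its rows and columns in $H$ multiplied by $1-\theta$, is at most $A'[S]$. By (F2),
$$\bar d_\mu(A_M[S])\le(1-\theta)^{-2|H|}\,\bar d_\mu(A'[S]).$$
So (13) also holds with $A'$ in place of $A_M$.

**Step 3: the short columns.** We claim that
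$$\mathbb E_S\Big[\bar d_\mu(A'[S])\prod_{i\in H'\setminus S}s_i^{-1}\Big]\le\exp\Big(\varepsilon K+O_{m_0}\Big(\frac{1+K}n\Big)\Big)P_{p_2}(A'). \tag{14}$$

First suppose $|\mu|\ge8m_0^2$. Then $\mu_1\ge8m_0$, so Theorem 2 applies to $\mu$. Note that $A'[H]=A[H]$. By Lemma 10 and (F1), the expression in brackets is at most $e^{\varepsilon K}\phi(S)$, where
$$\phi(S)=\varepsilon^{|H'\setminus S|}\operatorname{per}A'[S\cup H'] .$$
This function is nonnegative and increasing in $S$.

Let $\mathbb E^{(u)}$ denote expectation when indices enter $S$ independently with probability $u$. For $u=p_1$, Chebyshev's inequality shows that $|S|\ge|\mu|$ with probability $1-O(1/n)$. Hence $\mathbb E_S\phi\le(1+O(1/n))\,\mathbb E^{(p_1)}\phi$. Moreover,
$$\begin{aligned}\mathbb E^{(p_1)}\phi&=\big(p_1+(1-p_1)\varepsilon\big)^{|H'|}\,\mathbb E^{(p_1)}\operatorname{per}A'[S\cup H']\\&\le p_2^{|H'|}\,\mathbb E^{(p_2)}\operatorname{per}A'[S\cup H']\ \le\ P_{p_2}(A').\end{aligned}$$
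This proves (14) in the first case.

Now suppose $|\mu|<8m_0^2$. Lemma 10 and (F1) give
$$\prod_{i\in H'}s_i^{-1}\le e^{\varepsilon K}p_2^{|H'|}\operatorname{per}A'[H']\le e^{\varepsilon K}P_{p_2}(A').$$
The entries of $A'$ are bounded, so $\bar d_\mu(A'[S])\le1+O_{m_0}\big(\sum_{i,j\in S}|a'_{ij}-\delta_{ij}|\big)$. We also have
$$\sum_{i\ne j}|a_{ij}|\le2n|H|+n\sqrt K,\qquad|b_{ij}|\le\tfrac12(b_{ii}+b_{jj}).$$
Therefore $\mathbb E_S\,\bar d_\mu(A'[S])\le1+O_{m_0}((1+K)/n)$, and (14) follows again.

**Step 4: conclusion.** For small $y$, Lemmas 8 and 9 give
$$P_{p_2}(A')\le e^{O(y)K}P_{t_0}(A)\le e^{(O(y)-c)K}P_t(A).$$
Combining the steps,
$$\bar d_\lambda(A)\le\exp\Big(\big(\varepsilon-c+O(y)\big)K+O_{m_0}\Big(\frac{1+K}n\Big)\Big)P_t(A).$$
Choose $m_0$ so that the $O(y)$ term is at most $c/4$. Since $K\ge K_0$, we can then choose $n_1$ so that the last term is at most $cK/4$. The exponent is now negative. ∎

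*Proof of Theorem 1 for $S_n$.* Let $m_1$ be the value of $m_0$ for $p=1/2$. Let $n$ be large, and let $\lambda\vdash n$ have $\ell$ rows. There are three cases.

1. If $\lambda_1\ge8\ell$, apply Theorem 2.
2. If $\lambda_1\le n/(2m_1)$, the columns of height at most $m_1$ contain at most $n/2$ boxes. Apply Theorem 3 with $p=1/2$.
3. Otherwise $\ell>n/(16m_1)$. Put $p=1-1/(16m_1)$. For large $n$ the first column is taller than $m_0(p)$, and it contains more than $(1-p)n$ boxes. Apply Theorem 3 with this $p$. ∎

## 6. The other primitive groups

### Groups not containing $A_n$

A *base* of $G$ is a subset of $[n]$ whose pointwise stabilizer is trivial.

**Proposition 11.** *There is an absolute constant $k$ such that, if $[n]$ can be partitioned into $k$ bases of $G$, then $\sum_{\sigma\in G}|a_\sigma|\le\operatorname{per}A$ for every correlation matrix $A$. In particular, (1) holds for $G$.*

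*Proof.* Apply Lemma 9 with $(t_0,t)=(1/3,2/3)$ and Lemma 10 with $\varepsilon=1$. Put $s_i=1$ on $\Lambda$. Then
$$K=O(\log\operatorname{per}A),\qquad\prod_is_i^{-1}\le e^K\operatorname{per}A,\qquad\sum_{i\ne j}s_j|a_{ij}|^2=O(K).$$
The last estimate uses the bound on $\sum_j s_jx_jx_j^*$ for $i\in H$, and the bound on $\|A[\Lambda]\|$ for $i\in\Lambda$, $j\in H$. So for some absolute integer $k\ge2$,
$$\prod_i\sum_j|a_{ij}|^2\frac{s_j}{s_i}\le(\operatorname{per}A)^k .$$

Write $|a_\sigma|=\prod_i|a_{i\sigma(i)}|(s_{\sigma(i)}/s_i)^{1/k}$, and group the factors according to the $k$ bases. An element of $G$ is determined by its restriction to any base. Hölder's inequality therefore gives
$$\sum_{\sigma\in G}|a_\sigma|\le\prod_i\Big(\sum_j|a_{ij}|^k\frac{s_j}{s_i}\Big)^{1/k}\le\operatorname{per}A .\qquad∎$$

Let $G$ be primitive, not containing $A_n$. Assign the points independently and uniformly to $k$ classes.

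Suppose $G$ is not doubly transitive. Babai [B1] proved that for any $x\ne x'$ there are at least $(\sqrt n-1)/2$ points $v$ for which $(v,x)$ and $(v,x')$ lie in different $G$-orbits. A set containing such a point for every pair is a base. So the probability that some class is not a base is at most $kn^2(1-1/k)^{(\sqrt n-1)/2}$.

Suppose $G$ is doubly transitive. For large $n$, every nonidentity element moves at least $n/8$ points [Bo], and $|G|\le\exp(n^{o(1)})$ [B2]. So the failure probability is at most $k|G|(1-1/k)^{n/8}$.

Both bounds tend to zero, so Proposition 11 applies for large $n$.

### The alternating group

We use the classical description of the characters of $A_n$ [JK, §2.5]. If $\lambda\ne\lambda'$, the restriction of $\chi^\lambda$ is irreducible. Its normalized matrix function is $(\bar d_\lambda+\bar d_{\lambda'})/2$, which is at most $\operatorname{per}A$ by Section 5.

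If $\lambda=\lambda'$, the restriction splits into two characters, with normalized matrix functions $\bar d_\pm=\bar d_\lambda\pm\Psi$. The two characters differ only on one cycle type, which has distinct parts. So $\Psi$ is homogeneous of some degree $h\ge n-1$ in the off-diagonal entries.

A self-conjugate $\lambda$ falls under case 2 or 3 of Section 5. Hence $\bar d_\lambda\le P_t$ on correlation matrices, for an absolute $t<1$.

Let $v$ be a unit vector and let $\eta>0$ be a small absolute constant. The diagonal entries of $A+\eta vv^*$ are at least $1$, and their product is at most $e^\eta$. Rescaling to a correlation matrix and applying Lemma 8 gives
$$\bar d_\lambda(A+\eta vv^*)\le e^\eta P_t(A+\eta vv^*)=O(\operatorname{per}A).$$
By (F2), the derivatives of $\bar d_+$ and $\bar d_-$ at $A$ in the direction $vv^*$ are nonnegative, and their sum is $O(\operatorname{per}A)$. So the derivative of $\Psi$ in that direction is $O(\operatorname{per}A)$. The derivative of $\Psi$ in the direction $A-I$ is $h\Psi(A)$. The spectral decomposition of $A-I$ now gives
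$$|\Psi(A)|=O\big(n^{-1/2}\|A-I\|_F\big)\operatorname{per}A. \tag{15}$$

Apply Lemma 9 with parameters $t$ and $(1+t)/2$. This gives $\bar d_\lambda(A)\le e^{-cK}\operatorname{per}A$. There are three cases.

- If $e^{cK}\ge2$, then $\bar d_\pm(A)\le2\bar d_\lambda(A)\le\operatorname{per}A$.
- If $K$ is below a sufficiently small absolute constant, (F3) gives $\bar d_\pm(A)\le\operatorname{per}A$, because $A_n$ contains no transposition.
- Otherwise $K$ lies between two positive absolute constants. Then $\|A-I\|_F^2\le K+2K/c+K^2=O(1)$. By (15),
$$\bar d_\pm(A)\le\big(e^{-cK}+O(n^{-1/2})\big)\operatorname{per}A\le\operatorname{per}A$$
for large $n$.

All constants used above are effective. This completes the proof of Theorem 1. ∎
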